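\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcounter{mycount}
\newenvironment{letlist}{\begin{list}{\rm(\alph{mycount})}%
   {\usecounter{mycount}\labelwidth=1cm\itemsep 0pt}}{\end{list}}

\newcommand\HH{{\mathbb H}}
\newcommand\CC{{\mathbb C}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\sE{{\mathcal E}}
\newcommand\sL{{\mathcal L}}
\newcommand\sN{{\mathcal N}}
\newcommand\si{\sigma}
\newcommand\al{\alpha}
\newcommand\be{\beta}
\newcommand\ga{\gamma}
\newcommand\de{\delta}
\newcommand\ka{\kappa}
\newcommand\la{\lambda}
\newcommand\om{\omega}
\newcommand\eps{\epsilon}
\newcommand\oo{\infty}
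\newcommand\one{{\mathbf 1}}
\newcommand\RA{R_{\mathrm A}}
\newcommand\RB{R_{\mathrm B}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Ground state and vortex energy of the Kitaev model]
{Ground state and vortex energy of the\\ Kitaev honeycomb model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kitaev's honeycomb model is a quantum spin system on the hexagonal lattice,
with one coupling constant for each direction of edge. Its solution rests on
the assertion that the ground state contains no vortices. Lieb's flux phase
theorem justifies this only when two of the three couplings are equal. We
prove the assertion on large tori for all positive couplings, and show that
vortices cost an energy proportional to their number. This remains true in the
presence of a small three-spin interaction, and yields a spectral gap in the
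chiral phase. The energy of an isolated vortex is calculated exactly for all
couplings. In the isotropic case it is a combination of complete elliptic
integrals, equal to $0.15356\ldots$. The calculation represents a pair of
vortices by a Toeplitz determinant.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The honeycomb model of Kitaev \cite{Kit} is the basic example of a solvable
quantum spin liquid. A spin is placed at each vertex of the hexagonal lattice
$\HH$, and neighbouring spins interact with strength $a$, $b$, or $c$
according to the direction of the edge between them. Each hexagon carries a
conserved sign, and is called a \emph{vortex} when this sign is negative. Once
the signs are fixed, the model becomes a system of free fermions. The phase
diagram of \cite{Kit} is that of the fermions in the absence of vortices, and
it describes the spin system only if the ground state is indeed vortex-free.

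For this point, Kitaev appealed to the flux phase theorem of Lieb \cite{Lieb}
(see also \cite{MN}). That theorem is proved by reflection positivity, and
requires the couplings to be symmetric about lines that avoid the vertices.
Every such reflection of $\HH$ interchanges two directions of edge, so that
two of $a$, $b$, $c$ must be equal. Nor does the theorem cover the three-spin
interaction by which the chiral, or non-Abelian, phase is produced in
\cite{Kit}. Numerical and perturbative evidence that reflection symmetry is
dispensable was given, for related models on ladders, in \cite{CJLP}.

Our first result, Theorem \ref{thm:gs}, removes the symmetry assumption and
allows a small three-spin term. It shows in addition that the cost of a
collection of vortices is at least a constant multiple of their number. A
bound of this type was obtained for the isotropic square lattice by Goller and
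Porta \cite{GP}, using reflection positivity.

Our second result, Theorem \ref{thm:vortex}, is a formula for the energy
$\Delta$ of an isolated vortex. Kitaev found $\Delta$ to leading order when
one coupling dominates, and obtained the numerical value $0.1536$ when
$a=b=c=1$; see \cite[Sect.\ 5, App.\ A]{Kit}. The energy of two
\emph{adjacent} vortices was calculated by Panigrahi, Coleman, and Tsvelik
\cite{PCT}. We know of no earlier exact expression for $\Delta$. The formula
shows that $\Delta$ is analytic in $(a,b,c)$ except on the phase boundary,
where its slope is infinite.

The starting point is the method by which Grimmett and Li \cite{GL} located
the critical surface of the three-parameter polygon model on $\HH$, and whose
origins lie in the work of Montroll, Potts, and Ward \cite{MPW}. Two defects
are created by altering the weights along a straight path between them. The
resulting ratio of Kasteleyn determinants is a block Toeplitz determinant, to
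which the Szeg\H o--Widom theorem applies. We use this method for a Kasteleyn
matrix with an added mass $t$, and recover energies by integrating over $t$.
The Toeplitz symbol turns out to be unitary for all $a$, $b$, $c$. Behind this
lies the fact that the transfer matrix, although not self-adjoint, is normal.
Normality permits the insertion of defects in all rows at once, and it takes
the place of reflection positivity.

Section \ref{sec:model} contains the definitions and the two theorems. In
Section \ref{sec:ferm} we recall the fermion representation and prove a
locality estimate. The theorems are proved in Sections \ref{sec:pf1} and
\ref{sec:pf2}.

\section{The honeycomb model}\label{sec:model}

\subsection{The lattice on a torus}

Let $n\ge4$. The graph $\HH_n$ has a black vertex and a white vertex for each
$(j,k)\in(\ZZ/n\ZZ)^2$. The black vertex $(j,k)$ is joined to the white
vertices $(j,k)$, $(j+1,k)$, $(j,k+1)$ by edges of respective \emph{types}
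$x$, $y$, $z$. We draw $\HH_n$ on a flat torus, with $n^2$ regular hexagons of
unit side. Distances are Euclidean, and the position of a hexagon is that of
its centre. A non-contractible closed walk has at least $2n$ edges.

The vertices with second coordinate $k$ form the $k$th \emph{row}. The edges
of types $x$ and $y$ make each row into a cycle, and the edges of type $z$
join consecutive rows. The $n$ hexagons between two consecutive rows form a
\emph{band}.

\subsection{Definition of the model}

Let $a,b,c>0$, and set $J_e=a,b,c$ for edges $e$ of types $x,y,z$,
respectively. Each vertex $v$ carries a copy of $\CC^2$, with Pauli matrices
$\si_v^x$, $\si_v^y$, $\si_v^z$. A \emph{wedge} is a path $(v,v',v'')$ whose
first and second edges have types $\al$ and $\al'$, where $(\al,\al',\al'')$
is a cyclic permutation of $(x,y,z)$. For $\ka\in[-1,1]$, the Hamiltonian is
\begin{equation}\label{eq:H}
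H=-\sum_{e=\langle v,v'\rangle}J_e\,\si_v^{\al}\si_{v'}^{\al}
-\ka\sum_{(v,v',v'')}\si_v^{\al}\si_{v'}^{\al''}\si_{v''}^{\al'}.
\end{equation}
In the first sum $\al$ is the type of $e$, and the second sum is over wedges.
We write $E_0$ for the least eigenvalue of $H$.

For a hexagon $h$, let $W_h=\prod_{v\in h}\si_v^{\al(v)}$, where $\al(v)$ is
the type of the edge at $v$ that does not belong to $h$. The $W_h$ have
eigenvalues $\pm1$, and they commute with each other and with every term of
\eqref{eq:H}. The number of vortices is the operator
$$
\sN=\sum_h\tfrac12(1-W_h).
$$

\subsection{Sign configurations}

Let $u=(u_e)$ be an assignment of signs $\pm1$ to the edges. A hexagon $h$ is
a \emph{vortex} of $u$ if $w_h(u):=\prod_{e\in h}u_e$ equals $-1$. Let $N(u)$
be the number of vortices, and let $N^+(u)=\max\{N(u),1\}$. The configuration
with all signs positive is denoted $\one$. Two configurations lie in the same
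\emph{gauge class} if they are related by a sequence of moves, each of which
reverses the three signs at some vertex.

Let $A_u$ be the real antisymmetric matrix, indexed by the vertices, with
\begin{equation}\label{eq:A}
\begin{aligned}
A_u(v,v')&=J_eu_e &&\text{if $e=\langle v,v'\rangle$ and $v$ is black},\\
A_u(v,v'')&=\ka u_eu_{e'} &&\text{if $(v,v',v'')$ is a wedge with edges $e$, $e'$},
\end{aligned}
\end{equation}
and with no further non-zero entries beyond those required by antisymmetry.
Its eigenvalues are $\pm i\eps_m(u)$, where
$0\le\eps_1(u)\le\dots\le\eps_{n^2}(u)$, and they depend only on the gauge
class of $u$. As in \cite{Kit}, the energy of $u$ is defined to be
\begin{equation}\label{eq:E}
\sE(u)=-\sum_{m}\eps_m(u).
\end{equation}
Its relation to the spectrum of $H$ is recalled in Proposition \ref{prop:kit}.

\subsection{Main results}

Let
$$
d_0=a+b+c,\quad d_1=b+c-a,\quad d_2=c+a-b,\quad d_3=a+b-c.
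$$
At most one of these numbers fails to be positive. The \emph{critical surface}
$d_1d_2d_3=0$ separates Kitaev's two phases
$$
\RA=\{d_1d_2d_3<0\},\qquad \RB=\{d_1d_2d_3>0\}.
$$
Throughout, $C$ denotes a finite constant that depends only on $a$, $b$, $c$,
and that may change from line to line.

\begin{theorem}\label{thm:gs}
Let $a,b,c>0$. There exist $\ga,\ka_0,n_0>0$ such that the following hold for
$|\ka|\le\ka_0$.
\begin{letlist}
\item \emph{Absence of vortices.} For $n\ge n_0$,
$$
H\ge E_0+\ga\sN.
$$
In particular, every ground state satisfies $W_h=1$ for all $h$.
\item \emph{Spectral gap.} Suppose either that $(a,b,c)\in\RA$, or that
$(a,b,c)\in\RB$ and $\ka\ne0$. There exists $\ga'=\ga'(a,b,c,\ka)>0$ such
that, for all large $n$, the interval $[E_0,E_0+\ga']$ contains at most four
eigenvalues of $H$, counted with multiplicity, and these lie within
$Cn^{-1/6}$ of $E_0$.
\end{letlist}
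\end{theorem}

\begin{theorem}\label{thm:vortex}
Let $a,b,c>0$ and $\ka=0$. Set
\begin{align}
\psi(t)&=\arctan\frac{d_1}t+\arctan\frac{d_2}t+\arctan\frac{d_3}t
-\arctan\frac{d_0}t,\label{eq:psi}\\
\Delta&=-\frac1{2\pi}\int_0^\oo\log\cos\bigl(\tfrac12\psi(t)\bigr)\,dt.
\label{eq:Delta}
\end{align}
\begin{letlist}
\item \emph{Vortex energy.} If $4\le R\le n$, and the vortices of $u$ are at
distance at least $R$ from one another, then
$$
\bigl|\sE(u)-\sE(\one)-N(u)\Delta\bigr|\le CN^+(u)R^{-1/6}.
$$
\item \emph{Critical surface.} The function $\Delta$ is strictly positive, and
is real-analytic on $\RA\cup\RB$. As $d_1\to0$ with $d_2,d_3>0$ fixed,
$$
\Delta=\Delta\big|_{d_1=0}+\frac{d_1}{4\pi}\log\frac1{|d_1|}+O(|d_1|).
$$
\item \emph{Isotropic case.} If $a=b=c=1$, then
$$
\Delta=\frac34-\frac{9\mathbf E-\mathbf K}{4\pi}=0.15356\ldots,
$$
where $\mathbf K$ and $\mathbf E$ are the complete elliptic integrals of the
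first and second kinds with modulus $2\sqrt2/3$.
\end{letlist}
\end{theorem}

Part (c) agrees with Kitaev's numerical value. On substituting $t=cs$ in
\eqref{eq:Delta} and letting $c\to\oo$, one finds that
$\Delta\sim a^2b^2/(8c^3)$, which is the result of his fourth-order
perturbation theory.

We make no attempt to optimize the exponent $1/6$ or the constants $\ga$,
$\ka_0$. The three-spin term arises in \cite{Kit} as an approximation to a
weak magnetic field. A true field does not commute with the $W_h$, and is not
treated here.

\section{The fermion representation}\label{sec:ferm}

\subsection{The spin model as a fermion model}

The next proposition is Kitaev's reduction \cite[Sects 4, 6]{Kit}. The parity
condition is discussed further in \cite{PCL}.

\begin{proposition}[\cite{Kit}]\label{prop:kit}
The state space is an orthogonal sum of subspaces $\sL_u$, one for each gauge
class, which do not depend on the real parameters $a,b,c,\ka$. Each $\sL_u$ is
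invariant under $H$, and $W_h=w_h(u)$ on $\sL_u$. The eigenvalues of $H$ on
$\sL_u$ are
$$
\sE(u)+2\sum_{m\in S}\eps_m(u),
$$
where $S$ ranges either over all subsets of $\{1,\dots,n^2\}$ of even size, or
over all those of odd size.
\end{proposition}

We recall the construction in order to fix the normalization. One takes four
Majorana operators $\chi_v^x,\chi_v^y,\chi_v^z,\chi_v$ at each vertex, and
sets $\si_v^\al=i\chi_v^\al\chi_v$ on the subspace where
$\chi_v^x\chi_v^y\chi_v^z\chi_v=1$ for all $v$. For an edge
$e=\langle v,v'\rangle$ of type $\al$ with $v$ black, the operator
$u_e=i\chi_v^\al\chi_{v'}^\al$ is conserved, and
$\si_v^\al\si_{v'}^\al=-iu_e\chi_v\chi_{v'}$. The three-spin operator of a
wedge is $-i$ times the product of its two edge operators. Thus $H$ becomes
$\frac i2\sum_{v,v'}A_u(v,v')\chi_v\chi_{v'}$. The constraints at the vertices
identify configurations in the same gauge class, and their product fixes the
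fermion parity.

In particular, the least eigenvalue on $\sL_u$ is either $\sE(u)$ or
$\sE(u)+2\eps_1(u)$. We call the class \emph{even} when it is $\sE(u)$.

\subsection{The spectral curve}

On the infinite lattice $\HH$ with $u=\one$, the matrix \eqref{eq:A} has
Fourier transform
\begin{equation}\label{eq:symb}
\begin{pmatrix}i\ka s&f\\-\bar f&-i\ka s\end{pmatrix},\qquad
\begin{aligned}
f&=a+be^{i\theta}+ce^{i\phi},\\
s&=2\bigl(\sin\phi-\sin\theta+\sin(\theta-\phi)\bigr).
\end{aligned}
\end{equation}
The square of this matrix is $-\eps^2I$, where
$\eps(\theta,\phi)=\sqrt{|f|^2+\ka^2s^2}$. The zeros of $f$ are the points at
which the spectral curve $a+bz+cw=0$ meets the unit torus. We write
$\langle\cdot\rangle$ for the average over $(\theta,\phi)\in[0,2\pi)^2$, and
set
$$
e_\oo=-\langle\eps\rangle,\qquad r=r(\theta)=|a+be^{i\theta}|.
$$

There are four vortex-free gauge classes on $\HH_n$, corresponding to periodic
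or antiperiodic boundary conditions in the two directions. For each of them,
the $\eps_m(u)$ are the values of $\eps$ on one of the four disjoint grids
\begin{equation}\label{eq:grid}
\{(\theta,\phi):e^{in\theta}=\eta,\ e^{in\phi}=\eta'\},\qquad\eta,\eta'=\pm1.
\end{equation}

\begin{proposition}\label{prop:curve}
\mbox{}
\begin{letlist}
\item On $\RA$, the function $f$ has no zero. On the critical surface, it has
exactly one zero. On $\RB$, it has zeros, and $s\ne0$ at each of them.
\item For $\de>0$, the set $\{\eps\le\de\}$ has measure at most $C\de^{3/2}$.
\end{letlist}
\end{proposition}

\begin{proof}
A zero of $f$ is a triangle with sides $a$, $be^{i\theta}$, $ce^{i\phi}$. There
is no such triangle on $\RA$, and a single degenerate one on the critical
surface. On $\RB$, the numbers $ca\sin\phi$, $-ab\sin\theta$, and
$bc\sin(\theta-\phi)$ are equal, with modulus twice the area of the triangle.
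Hence $s\ne0$.

For given $\theta$, the set of $\phi$ with $|f|\le\de$ has measure at most
$C\de$, and is empty unless $|r-c|\le\de$. The last condition confines
$\cos\theta$ to an interval of length $C\de$, and thus confines $\theta$ to a
set of measure at most $C\de^{1/2}$. Part (b) follows since $\eps\ge|f|$.
\end{proof}

\subsection{The energy in terms of determinants}

For $t>0$, let
$$
D_u(t)=\det(t+A_u)=\prod_m\bigl(t^2+\eps_m(u)^2\bigr),\qquad
G_u(t)=n^2\bigl\langle\log(t^2+\eps^2)\bigr\rangle-\log D_u(t).
$$
Since $\int_0^\oo\log(1+\eps^2/t^2)\,dt=\pi\eps$, we have the following form
of Coulson's formula \cite{Cou}:
\begin{equation}\label{eq:coulson}
\sE(u)-n^2e_\oo=\frac1\pi\int_0^\oo G_u(t)\,dt.
\end{equation}
Such determinants were used in the flux phase problem by Lieb and Loss
\cite{LL}, who treated the case $t=0$ on planar bipartite graphs by means of
Kasteleyn's theorem.

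Let $L=(a+b+c+6)^2$ and $Y=I+A_u^2/L$, so that $0\le Y\le I$. Set
$$
y_m=\bigl\langle(1-\eps^2/L)^m\bigr\rangle,\qquad
\tau_m(u)=\sum_v\bigl(Y^m(v,v)-y_m\bigr).
$$
We have $\sqrt{1-y}=1-\sum_{m\ge1}c_my^m$ on $[0,1]$, with
$0<c_m\le m^{-3/2}$. By expanding the square root in
$\sE(u)=-\frac12\Tr\sqrt{L(I-Y)}$, and the logarithm in $G_u$, we obtain
\begin{align}
\sE(u)-n^2e_\oo&=\frac{\sqrt L}2\sum_{m\ge1}c_m\tau_m(u),\label{eq:Eser}\\
G_u(t)&=\frac12\sum_{m\ge1}\frac{q^m}m\tau_m(u),\qquad q=\frac L{t^2+L}.
\label{eq:Gser}
\end{align}

\subsection{A locality estimate}\label{ssec:local}

We shall bound $\tau_m(u)$ in terms of the number of vortices, uniformly in
$n$. For a vertex $v$, let $\rho(v)$ be the least integer $m\ge1$ such that
either $2m\ge n$, or some vortex lies within distance $2m$ of $v$. Then
\begin{equation}\label{eq:count}
\#\{v:\rho(v)\le d\}\le CN^+(u)\,d^2,\qquad d\ge1.
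\end{equation}

The entry $Y^m(v,v)$ is a sum over closed walks from $v$ with at most $4m$
edges. Each term is a coefficient independent of $u$, multiplied by the product
of the $u_e$ along the walk. If $2m<n$, the walk lifts to a closed walk of
$\HH$, and this product equals that of the $w_h(u)$ over the hexagons around
which the lift winds an odd number of times. These hexagons lie within distance
$2m$ of $v$. Therefore,
\begin{equation}\label{eq:local}
\text{if $2m<n$, then $Y^m(v,v)$ is determined by the vortices within distance
$2m$ of $v$,}
\end{equation}
by the same rule as on $\HH$. In particular, $Y^m(v,v)=y_m$ for $m<\rho(v)$.

\begin{lemma}\label{lem:tau}
For all $u$, $n\ge4$, $m\ge1$, and $|\ka|\le1$,
$$
|\tau_m(u)|\le CN^+(u)\,m^{1/3},\qquad
\bigl|\tau_m(u)-\tau_m(u)|_{\ka=0}\bigr|\le CN^+(u)\,m^3|\ka|.
$$
\end{lemma}

\begin{proof}
We use an argument of Carne \cite{Car}. Let $\xi_m$ be a sum of $m$ independent
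uniform signs, and let $P_d$ be the Chebyshev polynomial with
$P_d(\cos\theta)=\cos d\theta$. Then $y^m$ is the mean of $P_{|\xi_m|}(y)$, and
$|P_d|\le1$ on $[-1,1]$. Since $P_d(Y)(v,v)=\langle P_d(1-\eps^2/L)\rangle$
for $d<\rho(v)$,
\begin{equation}\label{eq:carne}
|Y^m(v,v)-y_m|\le2\,\mathbb P\bigl(|\xi_m|\ge\rho(v)\bigr)
\le4e^{-\rho(v)^2/(2m)}.
\end{equation}
By Proposition \ref{prop:curve}(b),
$y_m\le\langle e^{-m\eps^2/L}\rangle\le Cm^{-3/4}$.

Write $\rho=\rho(v)$. If $\rho>m^{13/24}$, the right side of \eqref{eq:carne}
is at most $4\exp(-\frac12\rho^{2/13})$. By \eqref{eq:count}, such vertices
contribute at most $CN^+(u)$ to $|\tau_m(u)|$.

If $\rho\le m^{13/24}$, let $m'=\lfloor\rho^{24/13}\rfloor$, so that
$1\le m'\le m$. Both $Y^m(v,v)$ and $y_m$ are non-negative and non-increasing
in $m$. By \eqref{eq:carne} applied to $m'$, both are at most
$$
y_{m'}+4\exp\bigl(-\tfrac12\rho^{2/13}\bigr)\le C\rho^{-18/13}.
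$$
We sum over dyadic ranges of $\rho$, using \eqref{eq:count}, and find that
these vertices contribute at most
$CN^+(u)(m^{13/24})^{8/13}=CN^+(u)m^{1/3}$.

For the second inequality, note that only the vertices with $\rho(v)\le m$
contribute to $\tau_m(u)$, whatever the value of $\ka$. There are at most
$CN^+(u)m^2$ of them, and both $Y^m(v,v)$ and $y_m$ are Lipschitz in $\ka$ with
constant $Cm$.
\end{proof}

\begin{proposition}\label{prop:local}
Write $\sE'_\ka(u)=\sE(u)-n^2e_\oo$. For all $n\ge4$ and $|\ka|\le1$,
\begin{letlist}
\item $|G_u(t)|\le CN^+(u)\min\{t^{-2/3},t^{-2}\}$ for $t>0$,
\item $|\sE'_\ka(u)|\le Cn^{-1/6}$ if $N(u)=0$,
\item $|\sE'_\ka(u)-\sE'_0(u)|\le CN^+(u)|\ka|^{1/16}$.
\end{letlist}
\end{proposition}

\begin{proof}
We insert Lemma \ref{lem:tau} into \eqref{eq:Eser}--\eqref{eq:Gser}. Part (a)
holds because $\sum_mq^mm^{-2/3}\le Cq(1-q)^{-1/3}$. The terms of
\eqref{eq:Eser} with $m\ge M$ have total modulus at most $CN^+(u)M^{-1/6}$.
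This gives (b), since in that case $\tau_m(u)=0$ for $2m<n$. It also bounds the
difference in (c) by $CN^+(u)(|\ka|M^{5/2}+M^{-1/6})$, and we take
$M=|\ka|^{-3/8}$.
\end{proof}

\section{Proof of Theorem \ref{thm:gs}}\label{sec:pf1}

\subsection{Outline of proof}

Suppose first that $\ka=0$. In Section \ref{ssec:ineq} we show that
$G_u(t)\ge-o(1)$ as $n\to\oo$, uniformly in $u$. For large $t$, the series
\eqref{eq:Gser} is dominated by a positive multiple of $N(u)$, while small
values of $t$ are controlled by Proposition \ref{prop:local}(a). Thus
\eqref{eq:coulson} gives a linear lower bound on the energy, which extends to
small $\ka$. It remains to check that the parity condition does not raise the
vortex-free energy above this bound, and this is done in Sections
\ref{ssec:parity}--\ref{ssec:end}.

\subsection{An inequality for the determinant}\label{ssec:ineq}

For $t>0$, let $\mu_+(\theta)>\mu_-(\theta)\ge0$ be the eigenvalues of the
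symmetric matrix
$$
M(\theta)=\begin{pmatrix}c^2&-ct\\-ct&t^2+r^2\end{pmatrix}.
$$
They satisfy
\begin{equation}\label{eq:mu}
\mu_++\mu_-=t^2+r^2+c^2,\quad\mu_+\mu_-=c^2r^2,\quad
\mu_+-\mu_-=\bigl|r^2+(t+ic)^2\bigr|.
\end{equation}
Let $\eta_k$ be the product of the $u_e$ around the $k$th row, and let
$\Theta_k$ be the set of the $n$ solutions $\theta\in[0,2\pi)$ of
$e^{in\theta}=\eta_k$.

\begin{proposition}\label{prop:ineq}
Let $\ka=0$. For every $u$ and $t>0$,
\begin{equation}\label{eq:ineq}
D_u(t)\le\prod_{k=1}^n\prod_{\theta\in\Theta_k}
\bigl(\mu_+(\theta)^{n/2}+\mu_-(\theta)^{n/2}\bigr)^{2/n}.
\end{equation}
Consequently, $G_u(t)\ge-o(1)$ as $n\to\oo$, uniformly in $u$ and in $t$
belonging to a compact subset of $(0,\oo)$.
\end{proposition}

\begin{proof}
Both sides of \eqref{eq:ineq} are continuous in $a$, so we may assume that
$a\ne b$, whence $r>0$. The edges of type $x$ form a perfect matching, so we
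may also assume, after a change of gauge, that their signs are positive.

Denote by $\be_k,\om_k\in\CC^n$ the restrictions of a vector to the black and
white vertices of the $k$th row. The image of this vector under $t+A_u$ has
white and black components
\begin{equation}\label{eq:rows}
t\om_k-F_k^*\be_k-cU_{k-1}^*\be_{k-1},\qquad
t\be_k+F_k\om_k+cU_k\om_{k+1}.
\end{equation}
Here $U_k$ is the diagonal matrix of the signs of the edges between rows $k$
and $k+1$, and $F_k=a+bS_k$ where $S_k$ is a signed cyclic shift. The matrix
$S_k$ is unitary, with eigenvalues $e^{i\theta}$, $\theta\in\Theta_k$.

We make the unitary change of variables
$\xi_k=(U_{k-1}^*\be_{k-1},\om_k)$. The pair \eqref{eq:rows} becomes
$Q_k(T_k\xi_k+V_k\xi_{k+1})$, where $V_k=U_k\oplus U_k$ and
$$
Q_k=\begin{pmatrix}-F_k^*&0\\t&c\end{pmatrix},\qquad
T_k=Q_k^{-1}\begin{pmatrix}-c&t\\0&F_k\end{pmatrix}
=(cF_k^*)^{-1}\begin{pmatrix}c^2&-ct\\-ct&t^2+F_k^*F_k\end{pmatrix}.
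$$
The factor $(cF_k^*)^{-1}$ multiplies each block. This is a cyclic block
bidiagonal system, and block elimination gives
\begin{equation}\label{eq:transfer}
D_u(t)=\bigl|\det\bigl(I-(-1)^nV_n^*T_n\cdots V_1^*T_1\bigr)\bigr|
\prod_{k=1}^n|\det Q_k|.
\end{equation}

In an orthonormal eigenbasis of $S_k$, the matrix $T_k$ is the direct sum of
the matrices $M(\theta)/\{c(a+be^{-i\theta})\}$, $\theta\in\Theta_k$. It is
therefore normal, with singular values $\mu_\pm/(cr)$. These are also the
singular values of $V_k^*T_k$. Furthermore,
$|\det Q_k|=\prod_{\theta\in\Theta_k}cr$.

For square matrices $X_1,\dots,X_n$ with singular values $s_j(X_k)$, we have
\begin{equation}\label{eq:holder}
|\det(I+X_n\cdots X_1)|\le\prod_{k=1}^n\prod_j\bigl(1+s_j(X_k)^n\bigr)^{1/n}.
\end{equation}
To see this, let $\Lambda(X)$ be the operator induced by $X$ on the full
exterior algebra. The map $\Lambda$ preserves products and adjoints, and
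$\Tr\Lambda(X)=\det(I+X)$. Thus \eqref{eq:holder} is H\"older's inequality
$|\Tr\Lambda(X_n)\cdots\Lambda(X_1)|\le\prod_k\|\Lambda(X_k)\|_n$ for Schatten
norms \cite[Chap.\ 2]{Sim}. (This step plays the role of the chessboard
estimate of \cite{FL}.) Inequality \eqref{eq:ineq} follows from
\eqref{eq:transfer} and \eqref{eq:holder}, because
$$
(cr)^n\Bigl(1+\frac{\mu_+^n}{(cr)^n}\Bigr)\Bigl(1+\frac{\mu_-^n}{(cr)^n}\Bigr)
=\bigl(\mu_+^{n/2}+\mu_-^{n/2}\bigr)^2.
$$

Now restrict $t$ to a compact subset of $(0,\oo)$. By \eqref{eq:mu},
$\log\mu_+$ is smooth in $(t,\theta)$, and $\mu_-/\mu_+$ is bounded away from
$1$. The Fourier coefficients of $\log\mu_+$ decay faster than any power, so
that
$$
\sum_{\theta\in\Theta_k}\log\mu_+(\theta)=n\langle\log\mu_+\rangle+O(n^{-2}).
$$
Hence $\log D_u(t)\le n^2\langle\log\mu_+\rangle+O(n^{-1})$. Finally, after a
shift of $\phi$ depending on $\theta$, we have
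$t^2+|f|^2=|\sqrt{\mu_+}+\sqrt{\mu_-}\,e^{i\phi}|^2$. Therefore
$\langle\log(t^2+\eps^2)\rangle=\langle\log\mu_+\rangle$.
\end{proof}

\begin{remark}[Arbitrary fluxes]
The above proof uses only that $|u_e|=1$. Proposition \ref{prop:ineq} is thus
valid for arbitrary magnetic fluxes through the hexagons, with $A_u$ taken to
be anti-Hermitian.
\end{remark}

\subsection{The cost of vortices}

\begin{proposition}\label{prop:cost}
There exist $\ga,\ka_0,n_0>0$ such that
$$
\sE(u)\ge n^2e_\oo+2\ga N(u)
$$
whenever $|\ka|\le\ka_0$, $n\ge n_0$, and $N(u)\ge1$.
\end{proposition}

\begin{proof}
Let $\ka=0$, and write $N=N(u)$. The matrix $-A_u^2$ is the square of the
symmetric adjacency matrix with weights $J_eu_e$. A closed walk with at most
six edges uses every edge an even number of times, unless it is one of the
twelve walks around some hexagon $h$, each of which has weight $(abc)^2w_h(u)$.
It follows that
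$$
\tau_1(u)=\tau_2(u)=0,\qquad\tau_3(u)=24(abc)^2L^{-3}N.
$$
By \eqref{eq:Gser} and Lemma \ref{lem:tau},
$G_u(t)\ge4(abc)^2L^{-3}q^3N-Cq^4N$ when $q\le\frac12$. Hence there exists
$T=T(a,b,c)$ such that $G_u(t)\ge2(abc)^2(t^2+L)^{-3}N$ for $t\ge T$. Define
$\ga>0$ by
$$
5\ga=\frac1\pi\int_T^\oo\frac{2(abc)^2}{(t^2+L)^3}\,dt.
$$

The range $[T,\oo)$ contributes at least $5\ga N$ to the right side of
\eqref{eq:coulson}. By Proposition \ref{prop:local}(a), we may choose
$\de=\de(a,b,c)\in(0,T)$ such that the range $(0,\de)$ contributes at least
$-\ga N$. By Proposition \ref{prop:ineq}, the range $[\de,T]$ contributes at
least $-\ga$ for all large $n$. Thus $\sE'_0(u)\ge3\ga N$. By Proposition
\ref{prop:local}(c), $\sE'_\ka(u)\ge2\ga N$ when $|\ka|$ is small.
\end{proof}

\subsection{The parity condition}\label{ssec:parity}

\begin{lemma}\label{lem:parity}
Suppose either that $(a,b,c)\in\RA$, or that $(a,b,c)\in\RB$ and $\ka\ne0$.
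Then $\min\eps>0$, and at least one vortex-free class is even.
\end{lemma}

\begin{proof}
The first claim holds by Proposition \ref{prop:curve}(a). A rotation of $\HH_n$
through $2\pi/3$, combined with a cyclic permutation of the Pauli matrices,
permutes $a$, $b$, $c$ cyclically. We may therefore assume that $c\ge a,b$.

Consider first the parameters $a=b=\ka=0$ and $c>0$. Then $\sE(u)=-cn^2$ for
all $u$. The eigenspace $V$ of $H$ with this eigenvalue is spanned by the
$\si^z$-configurations that agree at the two ends of each edge of type $z$, and
it has dimension $2^{n^2}$. By Proposition \ref{prop:kit}, the number of even
vortex-free classes is the dimension of the vortex-free part of $V$, namely
\begin{equation}\label{eq:dim}
2^{-n^2}\sum_S\Tr_VW_S,\qquad W_S:=\prod_{h\in S}W_h,
\end{equation}
where the sum is over all sets $S$ of hexagons.

The operator $W_h$ flips the spins at the ends of the two edges of type $z$ in
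$h$, and no others. Hence $\Tr_VW_S=0$ unless $S$ is a union of bands. The two
hexagons that share an edge of type $z$ act on its ends as $\si^x\otimes\si^y$
and $\si^y\otimes\si^x$, and the product of these in either order is
$\si^z\otimes\si^z$. For a band $S$, therefore, $W_S$ is the product of the
$\si_v^z$ over the two rows that bound it. Any product of operators $\si_v^z$
has trace $0$ or $2^{n^2}$ on $V$. Moreover, $W_S=I$ when $S$ is empty, and
when $S$ contains every hexagon. Thus \eqref{eq:dim} is at least $2$.

The difference between $\sE(u)$ and the least eigenvalue on $\sL_u$ is
continuous in the parameters, and has modulus $0$ or $2\eps_1(u)$. Evenness is
therefore preserved along any path of parameters on which $\eps_1(u)>0$. If
$c>a+b$, we use the path $(\nu a,\nu b,c,\nu\ka)$, $0\le\nu\le1$, on which
$\eps\ge c-a-b$. We conclude that at least two vortex-free classes are even.

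Finally, let $c<a+b$ and $\ka\ne0$. We use the path $(a,b,c',\ka)$, where $c'$
decreases from $2(a+b)$ to $c$. By Proposition \ref{prop:curve}(a), $\eps$ can
vanish on this path only when $c'=a+b$, and then only at one point
$(\theta,\phi)$. This point belongs to at most one of the grids
\eqref{eq:grid}. At least one of the two even classes therefore remains even.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gs}(a,\,b)}\label{ssec:end}

Let $\ga$, $\ka_0$, $n_0$ be as in Proposition \ref{prop:cost}. We claim that,
after decreasing $\ka_0$ and increasing $n_0$,
\begin{equation}\label{eq:upper}
E_0\le n^2e_\oo+\ga.
\end{equation}
On $\RA$, this holds by Lemma \ref{lem:parity} and Proposition
\ref{prop:local}(b). Off $\RA$, the function $f$ has a zero, whence
$\eps_1(\one)\le C/n+6|\ka|$. In this case \eqref{eq:upper} follows from
Proposition \ref{prop:local}(b), since $E_0\le\sE(\one)+2\eps_1(\one)$.

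On a subspace $\sL_u$ with $N(u)\ge1$, we now have
$$
H-E_0\ge\sE(u)-E_0\ge2\ga N(u)-\ga\ge\ga N(u).
$$
The corresponding inequality is trivial when $N(u)=0$, and part (a) is proved.

Under the hypothesis of (b), there are between one and four even vortex-free
classes. Each supplies an eigenvalue within $Cn^{-1/6}$ of $n^2e_\oo$. By
Propositions \ref{prop:kit}, \ref{prop:local}(b), and \ref{prop:cost}, every
other eigenvalue is at least
$$
n^2e_\oo+2\min\{\ga,\min\eps\}-Cn^{-1/6}.
$$
Part (b) follows with $\ga'=\min\{\ga,\min\eps\}$.

\section{Proof of Theorem \ref{thm:vortex}}\label{sec:pf2}

\subsection{Outline of proof}

In this section $\ka=0$. We show first that well separated vortices contribute
additively to the energy, each by an amount $\Delta_0$ that does not depend on
their positions. It is then enough to compute the energy of two distant
vortices in a single band. For these, the ratio $D_u/D_\one$ converges as
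$n\to\oo$ to a Toeplitz determinant, and the strong Szeg\H o theorem yields
$\Delta_0=\Delta$.

\subsection{Additivity}

Let $\tau_m^*$ be the sum $\sum_v(Y^m(v,v)-y_m)$ on the infinite lattice, for a
sign configuration with exactly one vortex. This is a finite sum, and it does
not depend on the configuration.

Let $u$ be as in Theorem \ref{thm:vortex}(a), and let $4m<R$. No vertex lies
within distance $2m$ of two vortices, and so $\tau_m(u)=N(u)\tau_m^*$ by
\eqref{eq:local}. Applied to two distant vortices on a large torus, Lemma
\ref{lem:tau} gives $|\tau_m^*|\le Cm^{1/3}$. We may therefore define
$\Delta_0=\frac12\sqrt L\sum_mc_m\tau_m^*$. By \eqref{eq:Eser}, Lemma
\ref{lem:tau}, and Proposition \ref{prop:local}(b),
\begin{equation}\label{eq:add}
\bigl|\sE(u)-\sE(\one)-N(u)\Delta_0\bigr|\le CN^+(u)R^{-1/6}.
\end{equation}

\subsection{A pair of vortices as a Toeplitz determinant}

For $n\ge2\ell$, let $u^\ell$ be obtained from $\one$ by reversing the signs of
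$\ell$ consecutive edges of type $z$ in one band. It has two vortices, at
distance $\ell\sqrt3$. For a function $g$ on the circle with Fourier
coefficients $\hat g_j$, we write $T_\ell(g)=(\hat g_{j-k})_{j,k=1}^\ell$.

\begin{proposition}\label{prop:toep}
For $t>0$,
$$
\lim_{n\to\oo}\frac{D_{u^\ell}(t)}{D_\one(t)}=|\det T_\ell(g)|^2,
\qquad\text{where}\quad
g(\theta)=\frac{r^2+(t+ic)^2}{|r^2+(t+ic)^2|}.
$$
\end{proposition}

\begin{proof}
The ratio equals $\det\{I+(t+A_\one)^{-1}(A_{u^\ell}-A_\one)\}$. The matrix
$A_{u^\ell}-A_\one$ vanishes apart from a block $-2c\Omega$ on the black and
white ends of each reversed edge, where
$\Omega=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. The
determinant thus reduces to one of order $2\ell$.

We relabel the white vertices so that the two ends of each edge of type $z$
have the same coordinates. This replaces $f$ in \eqref{eq:symb} by
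$\tilde f=c+(a+be^{i\theta})e^{-i\phi}$. The entries of $(t+A_\one)^{-1}$ are
Riemann sums of continuous functions. As $n\to\oo$, our determinant therefore
converges to the block Toeplitz determinant with symbol
$I-2c\,\Gamma(\theta)\Omega$, where
$$
\Gamma(\theta)=\frac1{2\pi}\int_0^{2\pi}
\begin{pmatrix}t&-\tilde f\\ \overline{\tilde f}&t\end{pmatrix}
\frac{d\phi}{t^2+|\tilde f|^2}.
$$
After a shift of $\phi$, we have $\tilde f=c+re^{-i\phi}$. Let
$\mu=\mu_+-\mu_-$. The $\phi$-average of $(t^2+|\tilde f|^2)^{-1}$ is $1/\mu$.
The imaginary part of $\tilde f$ contributes nothing, and
$2c\re\tilde f=(t^2+|\tilde f|^2)-(t^2+r^2-c^2)$. Hence
$$
\Gamma=\frac t\mu I-\frac1{2c}\Bigl(1-\frac{t^2+r^2-c^2}\mu\Bigr)\Omega,
\qquad
I-2c\,\Gamma\Omega=\frac{(t^2+r^2-c^2)I-2ct\,\Omega}\mu.
$$
On diagonalizing the constant matrix $\Omega$ and using \eqref{eq:mu}, the
symbol becomes $\mathrm{diag}(g,\bar g)$. The claim follows since
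$T_\ell(\bar g)=T_\ell(g)^*$.
\end{proof}

We use the strong Szeg\H o theorem in the following form (see \cite{Wid}): if
$V$ is a smooth complex-valued function on the circle, then
\begin{equation}\label{eq:szego}
\lim_{\ell\to\oo}e^{-\ell\hat V_0}\det T_\ell(e^V)
=\exp\Bigl(\sum_{k\ge1}k\hat V_k\hat V_{-k}\Bigr).
\end{equation}
Let
\begin{equation}\label{eq:XZ}
X(t)=t^4+2(a^2+b^2+c^2)t^2-d_0d_1d_2d_3,\qquad
Z(t)=\prod_{j=0}^3\sqrt{t^2+d_j^2}.
\end{equation}

\begin{proposition}\label{prop:limit}
For $t>0$, we have $0<\psi(t)<\pi$ and
\begin{equation}\label{eq:polar}
Z(t)e^{i\psi(t)}=X(t)+8iabc\,t.
\end{equation}
Moreover, $|\det T_\ell(g)|^2\to\cos(\frac12\psi(t))$ as $\ell\to\oo$.
\end{proposition}

\begin{proof}
Let $\zeta=\{a^2+b^2+(t+ic)^2\}/(2ab)$. Since $\im\zeta>0$, we may write
$\zeta=\cosh(\xi+i\eta)$ with $\xi>0$ and $0<\eta<\pi$. With
$\la=e^{-\xi-i\eta}$,
$$
r^2+(t+ic)^2=2ab(\zeta+\cos\theta)
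=\frac{ab}\la(1+\la e^{i\theta})(1+\la e^{-i\theta}).
$$
Thus $g=e^V$, where $V$ is smooth and purely imaginary, and
$\hat V_{\pm k}=i(-1)^{k+1}\im(\la^k)/k$ for $k\ge1$. Now
$2(\im\la^k)^2=|\la|^{2k}-\re\la^{2k}$, so that \eqref{eq:szego} gives
$$
\lim_{\ell\to\oo}|\det T_\ell(g)|^2=\frac{1-|\la|^2}{|1-\la^2|}
=\frac{\sinh\xi}{|\sinh\xi+i\sin\eta|}=\cos\vartheta,
$$
where $\vartheta=\arg(\sinh\xi+i\sin\eta)\in(0,\frac12\pi)$.

It remains to show that $2\vartheta=\psi$. We have
$$
(\sinh\xi+i\sin\eta)^2=|\zeta|^2-1+2i\im\zeta=(\zeta-1)(\bar\zeta+1),
$$
and
$$
2ab(\zeta-1)=(t+id_1)(t+id_2),\qquad2ab(\bar\zeta+1)=(t+id_3)(t-id_0).
$$
The product of the four linear factors is $Ze^{i\psi}$, and on multiplying out
we obtain \eqref{eq:polar}. It follows also that $2\vartheta=\psi$ modulo
$2\pi$. Both sides are continuous in $t$ and tend to $0$ as $t\to\oo$, and so
they are equal.
\end{proof}

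\subsection{Proof of Theorem \ref{thm:vortex}(a)}

By \eqref{eq:coulson},
$$
\sE(u^\ell)-\sE(\one)=-\frac1\pi\int_0^\oo\log\frac{D_{u^\ell}(t)}{D_\one(t)}\,dt.
$$
By Proposition \ref{prop:local}(a), the integrand has modulus at most
$C\min\{t^{-2/3},t^{-2}\}$, uniformly in $n$ and $\ell$. We let $n\to\oo$ and
then $\ell\to\oo$. By dominated convergence and Propositions
\ref{prop:toep}--\ref{prop:limit}, the right side tends to $2\Delta$. By
\eqref{eq:add}, the left side tends to $2\Delta_0$. Hence $\Delta_0=\Delta$,
and \eqref{eq:add} is the required inequality.

\subsection{Proofs of Theorem \ref{thm:vortex}(b,\,c)}

Since $0<\psi<\pi$, we have $\Delta>0$. By \eqref{eq:polar},
\begin{equation}\label{eq:trig}
\cos\tfrac12\psi\ge\tfrac12\sin\psi=\frac{4abc\,t}Z,\quad
\tan\tfrac12\psi=\frac{Z-X}{8abc\,t},\quad
\psi'=\frac{8abc\,(X-tX')}{Z^2},
\end{equation}
and $\psi=O(t^{-3})$ as $t\to\oo$. We may therefore integrate \eqref{eq:Delta}
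by parts, without boundary terms, to obtain
\begin{equation}\label{eq:parts}
\Delta=\frac1{4\pi}\int_0^\oo\frac{(tX'-X)(Z-X)}{Z^2}\,dt.
\end{equation}

\smallskip\noindent
\emph{Proof of (b).}
Fix a point with $d_1d_2d_3\ne0$. In a small complex neighbourhood of this
point, the numbers $d_j^2$ have real parts bounded away from zero and positive.
The integrand of \eqref{eq:parts} is then holomorphic in $(a,b,c)$, and is
bounded for bounded $t$. It is uniformly $O(t^{-6})$ as $t\to\oo$, because
$Z-X=(8abc\,t)^2/(Z+X)$. Hence $\Delta$ is analytic.

Now fix $d_2,d_3>0$, and write $\psi_d$ for $\psi$ when $d_1=d$, recalling that
$d_0=d+d_2+d_3$. Let $\Phi(\psi)=-\log\cos\frac12\psi$. By \eqref{eq:polar} and
\eqref{eq:psi}, we have $0<\psi_0<\frac12\pi$ and $\psi_0(t)=\frac12\pi+O(t)$.
Also, uniformly in $t$,
$$
\psi_d(t)-\psi_0(t)=\arctan(d/t)+O(|d|).
$$
In particular, when $d$ is small and $t\ge|d|$, both $\psi_d$ and $\psi_0$ lie
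in $[0,\frac45\pi]$, an interval on which $\Phi$ is smooth.

We split the integral of $\Phi(\psi_d)-\Phi(\psi_0)$ into three ranges. For
$t\le|d|$, we have $Z=O(|d|)$, and the first inequality of \eqref{eq:trig}
shows that the contribution is $O(|d|)$. For $t\ge1$, we have
$$
\frac{\partial\psi_d}{\partial d}=\frac t{t^2+d^2}-\frac t{t^2+d_0^2}=O(t^{-3}),
$$
and the contribution is again $O(|d|)$. For $|d|\le t\le1$, since
$\Phi'(\frac12\pi)=\frac12$,
$$
\Phi(\psi_d)-\Phi(\psi_0)=\frac d{2t}+O\Bigl(|d|+\frac{d^2}{t^2}\Bigr),
$$
and the contribution is $\frac12d\log(1/|d|)+O(|d|)$. The claim follows on
dividing by $2\pi$.

\smallskip\noindent
\emph{Proof of (c).}
When $a=b=c=1$, we have $X=t^4+6t^2-3$, $tX'-X=3(t^2+1)^2$, and
$Z^2=(t^2+1)^3(t^2+9)$. With $p(t)=\sqrt{(t^2+1)(t^2+9)}$, equation
\eqref{eq:parts} becomes
$$
\Delta=\frac3{4\pi}\int_0^\oo
\left\{\frac1{t^2+1}+\frac3{t^2+9}+\frac1{p(t)}
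-\Bigl(1-\frac{t^2}{p(t)}\Bigr)\right\}dt.
$$
The first two terms each integrate to $\frac12\pi$. The others are the standard
elliptic integrals
$$
\int_0^\oo\frac{dt}{p(t)}=\frac{\mathbf K}3,\qquad
\int_0^\oo\Bigl(1-\frac{t^2}{p(t)}\Bigr)dt=3\mathbf E,
$$
with squared modulus $1-\frac19$. This proves the formula, and the numerical
value follows from $\mathbf K=2.52862\ldots$ and $\mathbf E=1.11374\ldots$.

\end{document}
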